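# The $\mathsf e$-operator and the Alexander grading of instanton knot homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sano defined an operator $\mathsf e$ of bidegree $(-2,4)$ on Khovanov homology and asked whether it has a counterpart in singular instanton homology. We construct the counterpart from a Seifert surface. We prove that its eigenspaces give the Alexander grading, and that $\mathsf e$ is its leading term under the Kronheimer–Mrowka spectral sequence. It follows that the rank of $\mathsf e$ on reduced Khovanov homology is at least the dimension of instanton knot homology in positive Alexander gradings. In particular, $\mathsf e$ vanishes only for the unknot, and has rank one only for the trefoils and the figure-eight knot. We also determine the spectral sequence of the $(4,5)$-torus knot.

## 1. Introduction

For a knot $K\subset S^3$ with mirror $K^*$, Kronheimer and Mrowka [KM11a] constructed a spectral sequence from the reduced Khovanov homology $\widetilde{Kh}(K)$ to the singular instanton homology $I^\natural(K^*)$. Over $\mathbb C$, the limit is isomorphic to the instanton knot homology $KHI(K^*)$, whose *Alexander grading* detects the genus and fiberedness [KM10a, KM10b]. This is how Khovanov homology was shown to detect the unknot [KM11a] and the trefoils [BS22]. Both arguments pass only a total dimension from one theory to the other. The Alexander grading is defined by a Seifert surface, which does not survive unoriented resolutions, and so it is lost on the way (see the introduction of [Xie18b]).

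Recently, Sano [San26a] defined an operator $\mathsf e$ on Khovanov homology, modeled on the tautological class of Gorsky, Hogancamp and Mellit [GHM24]. It separates the Conway knot from the Kinoshita–Terasaka knot, and it gives new obstructions to sliceness [San26b]. Its definition is combinatorial, and Sano asked for an operator on instanton homology that is compatible with it [San26a, Future directions, 2].

We answer this question for knots. The operator that we find is the one that defines the Alexander grading. Throughout, coefficients are in $\mathbb C$.

### The $\mathsf e$-operator

Let $\mathcal D$ be an oriented diagram of $K$ with $n$ crossings, a base point and a checkerboard coloring. Let $X_p$ be the dot operator at a point $p$ on the reduced complex $\widetilde{CKh}(\mathcal D)$. As in [San26a], it has bidegree $(i,j)=(0,2)$, and the quantum grading $j$ takes even values. Put $\varepsilon_p=1$ if a black region lies to the left of $p$, and $\varepsilon_p=-1$ otherwise.

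Write $d=\sum_c d_c$ as a sum over crossings. Reversing the saddles in $d_c$ gives the *dot-sliding homotopy* $\chi_c$ of [HN13, BaS15]. If the knot passes from $p$ to $q$ through $c$, then
$$[d_c,\ \varepsilon_p\chi_c]=\varepsilon_pX_p-\varepsilon_qX_q. \tag{1.1}$$
List the maps $\varepsilon_p\chi_c$ for the $2n$ passages, in order from the base point, as $\hat\chi_1,\dots,\hat\chi_{2n}$. Their sum is zero. Sano's operator is the chain map
$$\mathsf e=\sum_{k<l}\hat\chi_k\hat\chi_l ,$$
and its action on $\widetilde{Kh}(K)$ is a knot invariant [San26a, §3].

### Connection with instanton homology

Let $g$ be the genus of $K$. Put $k_a=\dim KHI(K,a)$, where $a$ is the Alexander grading. These numbers are unchanged by $a\mapsto-a$ and by mirroring.

**Theorem 1.** *A Seifert surface of $K$ defines an operator $\mu$ on $I^\natural(K)$ of degree $2$ mod $4$. It does not depend on the surface, and it commutes with the maps induced by concordances. It is diagonalizable, and for some $\kappa\in\{1,\sqrt{-1}\}$ its eigenvalues are the numbers $2\kappa a$ with $|a|\le g$, with multiplicities $k_a$.*

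**Theorem 2.** *Let $(E_r,d_r)$ be the Kronheimer–Mrowka spectral sequence, with $E_1=\widetilde{CKh}(\mathcal D)$ and limit $I^\natural(K^*)$. Then $\mathsf e$ induces an operator on every page, commuting with $d_r$. The operator $\mu$ lowers the filtration of $I^\natural(K^*)$ by at most $2$, and the resulting map $E_\infty^i\to E_\infty^{i-2}$ is the operator $\mathsf e_\infty$ induced by $\mathsf e$.*

Xie studied operators on the instanton cube associated with a closed surface [Xie18a] and with a point of the link [Xie18b], and we use his description of the latter. Three things are different here.

(i) A Seifert surface has boundary on the singular locus. Its $\mu$-class needs a correction, given by a double integral along the knot, and $\mathsf e$ comes entirely from this correction.

(ii) The surface runs through every crossing, so it cannot be used to cut down the moduli spaces of the cube. We divide it into pieces that involve one crossing each, and move these to the cube algebraically.

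(iii) To compare the eigenvalues of $\mu$ with the rank of $\mathsf e$, we must exclude a term of filtration degree $0$. For this we use the flip symmetry of [KM93].

### Applications

**Theorem 3.** *For every knot $K$, every even $b$ and every odd $b'$, the operator $\mathsf e$ on $\widetilde{Kh}(K)$ satisfies*
$$\sum_{a>0}k_a\ \le\ \operatorname{rank}\mathsf e\ \le\ \dim\widetilde{Kh}(K)-k_b-k_{b'} .$$

The Euler characteristic of $KHI$ is, up to sign, the Alexander polynomial $\sum_a\Delta_at^a$ [KM10b, Lim10]. Hence
$$\operatorname{rank}\mathsf e\ \ge\ \sum_{a>0}|\Delta_a|,$$
an inequality between two combinatorial invariants. We also obtain the following.

**Theorem 4.** *The operator $\mathsf e$ on $\widetilde{Kh}(K)$ is zero if and only if $K$ is the unknot. It has rank one if and only if $K$ is a trefoil or the figure-eight knot.*

Thus every nontrivial knot has a bidegree $(i,j)$ for which both $\widetilde{Kh}{}^{i,j}$ and $\widetilde{Kh}{}^{i-2,j+4}$ are nonzero.

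The first known nontrivial higher differential in the spectral sequence occurs for the $(4,5)$-torus knot [KM14, §11]. Its position had been narrowed down to two candidates ([LZ20, §4.1]; see also [Lob26]). We determine it in Proposition 5.3.

### Future directions

1. We treat only knots and concordances. For a link, one expects an operator for each component, related to the multivariable Alexander grading.
2. We prove that $\mathsf e_\infty^{\,g+1}=0$. We do not know the best bound of this kind on $\widetilde{Kh}(K)$ itself.

### Organization

Section 2 contains the algebra. Section 3 defines $\mu$ and proves Theorem 1. Section 4 proves Theorem 2 and describes the flip symmetry on the spectral sequence. Section 5 proves Theorems 3 and 4 and gives examples.

## 2. Cubes and sliding systems

Complexes in this section are finite-dimensional and $\mathbb Z/4$-graded. We use the Koszul sign rule, and $[\cdot,\cdot]$ is the super-commutator.

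### 2.1. Rotation of a cube

Let $N=\{1,\dots,n\}$. A *cube* is a complex $(X,D)$ with a decomposition $X=\bigoplus_{S\subset N}X_S$ such that each $X_{\ge T}=\bigoplus_{S\supset T}X_S$ is a subcomplex. An endomorphism is *monotone* if it preserves each $X_{\ge T}$.

For $c\in N$, let $X^c=X/X_{\ge\{c\}}$, a cube on $N\setminus\{c\}$. Put $X^0=X$. A monotone map induces maps on the quotients $X^c$ and $X_\varnothing$, which we denote by the same letter.

**Definition 2.1.** Let $\theta_1,\dots,\theta_n$ be exterior variables, and put $\theta_T=\prod_{c\in T}\theta_c$. The *rotation* of $X$ is
$$RX=\bigoplus_{T\subset N}\theta_TX_{\ge T},\qquad \partial=D+\sum_c\frac{\partial}{\partial\theta_c}.$$
We call $\theta_TX_{\ge T}$ the *vertex* $T$, and we filter $RX$ by $-|T|$.

The spectral sequence has $E_1=\bigoplus_TH(X_{\ge T})$. Its differential is $\sum_cd_c$, where $d_c$ is induced by $\partial/\partial\theta_c$. Monotone maps act on $RX$ and preserve each vertex. One can also rotate in only some of the coordinates.

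Setting $\theta_c=0$ and dividing by $X_{\ge\{c\}}$ gives a surjective chain map $\pi_c\colon RX\to RX^c$. Left multiplication by $\theta_c$ preserves $\ker\pi_c$ and satisfies $[\partial,\theta_c]=1$ there. So $\pi_c$ is a quasi-isomorphism. By iteration, so is the projection $\pi\colon RX\to X_\varnothing$.

Call an endomorphism of $RX$ *local at $c$* if it preserves $\ker\pi_c$ and sends each vertex $T$ into the vertices $T'\subset T\cup\{c\}$. Such maps form a dg algebra containing the monotone maps.

**Lemma 2.2.** *Let $h$ be a monotone map of $X^c$. Let $y$ be local at $c$, with $[\partial,y]=0$ and $\pi_cy=[D,h]\pi_c$. Then there is a map $\tilde h$, local at $c$, with $\pi_c\tilde h=h\pi_c$ and $[\partial,\tilde h]=y$.*

*Proof.* Extend $h$ by zero to a monotone map of $X$. Then $y-[\partial,h]$ is closed and has image in $\ker\pi_c$. Put $\tilde h=h+\theta_c(y-[\partial,h])$. ∎

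### 2.2. Sliding systems

Fix a sequence $c(1),\dots,c(\ell)$ in $\{0\}\cup N$. We write $\sum_{j\in c}$ for the sum over those $j$ with $c(j)=c$.

**Definition 2.3.** A *sliding system* on $X$ consists of the following monotone maps:

- even chain maps $x_j,x'_j$ of $X$ for $0\le j\le\ell$, with $x_\ell=-x_0$ and $x'_\ell=-x'_0$;
- odd maps $\xi_j,\xi'_j$ of $X^{c(j)}$, with $[D,\xi_j]=x_{j-1}-x_j$ and $[D,\xi'_j]=x'_{j-1}-x'_j$;
- odd maps $\vartheta_c$ of $X$ and even maps $u_c$ of $X^c$ for $0\le c\le n$, with $\sum_c\vartheta_c=0$.

They are required to satisfy
$$[D,\vartheta_c]=\sum_{j\in c}(x_jx'_j-x_{j-1}x'_{j-1})\quad\text{on }X,\tag{2.1}$$
$$[D,u_c]=\vartheta_c+\sum_{j\in c}(x_{j-1}\xi'_j+\xi_jx'_j)\quad\text{on }X^c.\tag{2.2}$$

All these maps act on $X_\varnothing$. There we put
$$u=\sum_cu_c+\sum_{j<k}\xi_j\xi'_k-\frac12\sum_{j,k}\xi_j\xi'_k.\tag{2.3}$$

**Proposition 2.4.** *There is a chain map $U$ of $RX$ with $\pi U=u\pi$ that lowers the filtration by at most $2$. It induces on $E_1$ the map*
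$$\sum_{j<k}\eta_j\eta'_k-\frac12\sum_{j,k}\eta_j\eta'_k .$$
*Here $\eta_j=0$ if $c(j)=0$. If $c(j)=c\neq0$, then $\eta_j$ goes backwards along the edges in direction $c$ and satisfies $[d_c,\eta_j]=x_{j-1}-x_j$. The same holds with primes.*

*Proof.* For $c=0$ the maps $\xi_j,\xi'_j,u_0$ already act on $RX$, and we take them as their own lifts. Let $c\ne0$. Lemma 2.2 lifts $\xi_j$ and $\xi'_j$, for $c(j)=c$, to maps $\tilde\xi_j$ and $\tilde\xi'_j$ that are local at $c$ and satisfy the same equations. With these lifts, the right-hand side of (2.2) is local at $c$, and it is closed by (2.1). So the lemma also lifts $u_c$ to a solution $\tilde u_c$ of (2.2).

Define $U$ by (2.3), using the lifts. Write $\tilde\xi=\sum_j\tilde\xi_j$ and $\tilde\xi'=\sum_j\tilde\xi'_j$. Telescoping gives
$$\Big[\partial,\sum_{j<k}\tilde\xi_j\tilde\xi'_k\Big]=x_0\tilde\xi'-\tilde\xi x'_0-\sum_j(x_{j-1}\tilde\xi'_j+\tilde\xi_jx'_j),\qquad [\partial,\tilde\xi\tilde\xi']=2x_0\tilde\xi'-2\tilde\xi x'_0 .\tag{2.4}$$
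Hence $[\partial,U]=\sum_c\vartheta_c=0$. Since $\pi$ factors through each $\pi_c$, we have $\pi U=u\pi$.

A map local at $c$ lowers the filtration by at most $1$, and it does so only through its components $T\to T\cup\{c\}$. These components of $\tilde\xi_j$ super-commute with $D$. Let $\eta_j$ be the map they induce on $E_1$. The components $T\to T$ of the equation for $\tilde\xi_j$ give $[d_c,\eta_j]=x_{j-1}-x_j$ on $E_1$. Only the quadratic terms of $U$ can lower the filtration by $2$, and they give the stated formula. ∎

### 2.3. Leading terms and eigenvalues

**Lemma 2.5.** *Let $H$ be a $\mathbb Z/4$-graded vector space with a finite decreasing filtration by graded subspaces. Suppose that $\operatorname{gr}^iH$ lies in degree $i_0-i$ for a fixed $i_0$. Let $\mu$ be an operator of degree $2$ that lowers the filtration by at most $2$, with leading term $e\colon\operatorname{gr}^iH\to\operatorname{gr}^{i-2}H$. Then:*

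1. *$\mu$ has at most $2\operatorname{rank}e$ nonzero eigenvalues, counted with multiplicity;*
2. *$\dim\ker(\mu-\lambda)\le\dim\ker e$ for every $\lambda\in\mathbb C$.*

*Proof.* (1) Split the filtration by graded subspaces. Then $\mu$ changes $i$ by amounts congruent to $2$ mod $4$. So $\mu=e+\nu$, where $\nu$ raises $i$ by at least $2$.

Let $r$ be the number of nonzero eigenvalues, so that $\operatorname{tr}\Lambda^r\mu\ne0$. Expand $\Lambda^r(e+\nu)$. The term with $s$ factors $e$ raises the total value of $i$ by at least $2(r-2s)$, so it is traceless if $2s<r$. It vanishes if $s>\operatorname{rank}e$. Hence $r\le2\operatorname{rank}e$.

(2) The leading term of an eigenvector of $\mu$ lies in $\ker e$. ∎

## 3. The operator $\mu$ on instanton homology

### 3.1. Preliminaries

We use the singular instanton theory of [KM11a]. Let $L$ be a small meridian of $K$ at the base point, and let $\omega$ be a short arc from the base point to $L$. A configuration is an $SU(2)$-connection on the complement of $K\cup L\cup\omega$, with traceless limiting holonomy around $K\cup L$ and holonomy $-1$ around $\omega$. Let $\mathcal B$ be the space of configurations modulo determinant-one gauge transformations. The associated Floer complex $C^\natural(K)$ is $\mathbb Z/4$-graded, and its homology is $I^\natural(K)$.

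The adjoint bundles form a universal orbifold $SO(3)$-bundle $\mathbb E$ over $\mathcal B\times S^3$. Along the singular locus it splits as $\mathbb O\oplus\mathbb K$, where $\mathbb O$ is the line fixed by the meridional holonomy and $\mathbb K$ is a plane.

Away from $\partial\omega$, an orientation of the link selects an eigenline of the $SU(2)$-holonomy, and so orients $\mathbb O$ and $\mathbb K$. This orientation is reversed on passing an endpoint of $\omega$. Thus $\mathbb O$ is the Möbius bundle on each of $K$ and $L$ (see [Xie18b, §2]). In particular, every configuration on a connected region containing $L$ is irreducible.

### 3.2. The class of a Seifert surface

More generally, let $M$ be a 3-manifold or a 4-dimensional cobordism, with singular locus $\Gamma$. Suppose that each component of $\Gamma$ is a circle or an annulus on which $\mathbb O$ is nontrivial. Let $\mathcal B$ be the space of irreducible configurations.

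Choose rational cocycles $P$ and $x$ on $BSO(3)$ and $BO(2)$, representing $p_1$ and the twisted Euler class, such that $P$ restricts to $x\smile x$. Pull them back to $\mathcal B\times M$ and $\mathcal B\times\Gamma$. Over $\mathbb Q$ we need not distinguish an orbifold from its underlying space.

A circle has no rational cohomology with Möbius coefficients. By the Künneth formula, neither does $\mathcal B\times\Gamma$. Hence $x=\delta\zeta$ for a twisted cochain $\zeta$, which is unique up to a coboundary. The pair $(P,\zeta\smile x)$ therefore defines a class
$$\tilde p_1\in H^4(\mathcal B\times M,\ \mathcal B\times\Gamma;\ \mathbb Q).$$
It is independent of the choices, because $H^3(BO(2);\mathbb Q)=0$, and it is natural under restriction.

**Definition 3.1.** For $[\Sigma]\in H_2(M,\Gamma)$, put $\mu(\Sigma)=-\frac14\,\tilde p_1/[\Sigma]\in H^2(\mathcal B;\mathbb Q)$.

For a closed surface this is Donaldson's class. A class in $H^2(\mathcal B;\mathbb Q)$ acts on Floer homology by cutting down two-dimensional moduli spaces. A cobordism map intertwines two such operators if the classes have the same pull-back to the configuration space of the cobordism [Don02, KM11b]. This gives the following.

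**Lemma 3.2.** *The map of a cobordism $(M,\Gamma)$ as above intertwines $\mu(\Sigma_0)$ and $\mu(\Sigma_1)$ whenever $[\Sigma_0]=[\Sigma_1]$ in $H_2(M,\Gamma)$.*

We define $\mu=\mu(\Sigma)$ on $I^\natural(K)$, where $\Sigma$ is a Seifert surface. Its relative homology class does not depend on the choice. A concordance, together with Seifert surfaces at its ends, is a null-homologous cycle in $[0,1]\times S^3$. So $\mu$ commutes with concordance maps.

### 3.3. The flip symmetry

Take the flat real line bundle with holonomy $-1$ around $K$ and $+1$ around $L$. Tensoring with it is the *flip symmetry* [KM93, §2]. It identifies the Floer complex with the complex defined by the transported perturbation. Composing with a continuation map gives an automorphism $\iota$ of $I^\natural(K)$, defined up to sign.

The flip does not change the adjoint connection. So it preserves the dimensions of moduli spaces and the class $\tilde p_1$, and $\iota$ commutes with $\mu$. It exchanges the two eigenlines along $K$, so it reverses the orientation of $\mathbb K$ there.

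### 3.4. Eigenvalues

We recall two results.

**Excision** [KM11a, §5, in particular Theorem 5.6]. Cut $S^3$ along the boundaries of thin tubular neighborhoods of $K$ and $L$, and reglue so that longitudes and meridians are exchanged. The two solid tori form $S^3$ with a Hopf link, whose Floer homology is $\mathbb C$. The remainder is a closed manifold
$$Y=(S^3\setminus\nu K)\cup(T_0\times S^1),$$
where $T_0$ is a punctured torus. The arc $\omega$ becomes a curve $w$ meeting the gluing torus $\mathbb T$ once.

The group $I(Y)_w$ is $\mathbb Z/8$-graded. A surface $F$ with $w\cdot F$ odd defines an involution $\psi_F$ of degree $4$, up to sign, by tensoring with the real line bundle dual to $F$. The excision cobordism gives a map $\Phi\colon I^\natural(K)\to I(Y)_w$. Its composite with the projection to one eigenspace of $\psi_{\mathbb T}$ is an isomorphism.

Let $\bar\Sigma=\Sigma\cup T_0$. By definition, $KHI(K,a)$ is the generalized eigenspace in $I(Y)_w$ on which $(\mu(\mathrm{pt}),\mu(\bar\Sigma))=(2,2a)$ [KM10b, §2].

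**Muñoz's relations** [Mu99]. Let $F\subset Y$ be connected of genus $r\geq1$, with $w\cdot F$ odd and a symplectic basis $l_s,l'_s$. Put
$$\alpha=2\mu(F),\qquad\beta=-4\mu(\mathrm{pt}),\qquad\gamma=-2\sum_s\mu(l_s)\mu(l'_s).$$
If $r=1$, then $\mu(l_1)=\mu(l'_1)=0$. If $\gamma=0$ on $I(Y)_w$, then for a suitable sign of $\psi_F$ we have $A_r=B_r=0$, where $A_0=1$, $B_0=0$ and
$$A_{s+1}=\alpha A_s+s^2B_s,\qquad B_{s+1}=\big(\beta+(-1)^{s+1}8\psi_F\big)A_s.\tag{3.1}$$

Muñoz proves these relations for the relative invariants of $D^2\times F$, modulo the involution. Stretching the neck around $D^2\times F\subset\mathbb R\times Y$, as in [KM10a, Corollary 7.2], gives them on the part of $I(Y)_w$ where $\psi_F=1$. The equations are homogeneous mod $8$, so they also hold where $\psi_F=-1$.

**Proposition 3.3.** *The operator $\mu$ is diagonalizable, with eigenvalues and multiplicities as in Theorem 1. Up to an overall nonzero constant, $\iota$ acts on the $2\kappa a$-eigenspace as $(-1)^a$.*

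*Proof.* Choose $\Sigma$ of genus $g$, meeting $L$ once. It meets the two excision tori in curves that are matched by the gluing. So it sweeps out a 3-chain in the excision cobordism, from $\Sigma$ to the union of $\bar\Sigma$ and a disk bounded by a component of the Hopf link. The singular locus of this cobordism consists of two annuli, so Lemma 3.2 applies. The operator of the disk is zero for degree reasons. Hence $\Phi\mu=\mu(\bar\Sigma)\Phi$.

The line bundle of the flip extends over the cobordism as the dual of the same 3-chain. So, up to sign, $\Phi$ intertwines $\iota$ with tensoring by the dual of $\bar\Sigma$.

The relations for $\mathbb T$ give $\mu(\mathbb T)=0$ and $\beta=8\psi_{\mathbb T}$. Thus $(I^\natural(K),\mu)$ is identified with the eigenspace $\beta=8\epsilon$, equipped with $\mu(\bar\Sigma)$, for some $\epsilon=\pm1$. Put $\kappa=\sqrt{-\epsilon}$.

Let $F$ be the oriented cut-and-paste sum of $\bar\Sigma$ and $\mathbb T$. It has genus $g+1$, the number $w\cdot F$ is odd, and $\mu(F)=\mu(\bar\Sigma)$. It has a symplectic basis in which $2g$ curves lie on $\Sigma$ and a further one lies on $\mathbb T$. The curves on $\Sigma$ are null-homologous in $Y$, and the curve on $\mathbb T$ acts as zero. So $\gamma=0$. Moreover $\iota$ corresponds to a multiple of $\psi_F\psi_{\mathbb T}$.

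On the subspace $\psi_F=\epsilon$, the recursion (3.1) gives $B_{s+1}=16\epsilon A_s$ for odd $s$, and $B_{s+1}=0$ for even $s$. Hence $A_1=\alpha$, and $A_{s+1}=(\alpha^2+16\epsilon s^2)A_{s-1}$ for even $s>0$. One of the equations $A_{g+1}=0$ and $B_{g+1}=0$ then reads
$$\prod_{|a|\le g,\ a\text{ even}}(\mu-2\kappa a)=0.$$
On the subspace $\psi_F=-\epsilon$, the same computation gives the product over odd $a$. These polynomials have simple roots, so $\mu$ is diagonalizable and $\iota$ acts as claimed.

If $\epsilon=-1$, the eigenspaces are the groups $KHI(K,a)$ by definition. If $\epsilon=1$, multiply the part of $I(Y)_w$ of degree $s$ by $\exp(\pi\sqrt{-1}\,s/4)$. This changes the sign of $\beta$ and multiplies $\mu(\bar\Sigma)$ by $\pm\sqrt{-1}$, so the multiplicities are again $k_a$. ∎

This completes the proof of Theorem 1.

## 4. Relation with Khovanov homology

### 4.1. The instanton cubes

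We now work with $K^*$. Choose disjoint balls $B_c$ around the crossings, away from $L$ and $\omega$. Let $\Omega_0$ be the complement of their interiors, and put $\Omega_c=\Omega_0\cup B_c$. Label the crossing of $K^*$ and the two resolutions of $\mathcal D$ by $*<0<1$. These are the labels $2,1,0$ of [KM11a]. Each $v\in\{*,0,1\}^N$ gives a link $K_v$. We use the following facts from [KM11a, §§6–8].

**(K1)** Let each coordinate range over $\{*,0\}$ or over $\{0,1\}$. For $v\le v'$ there is a saddle cobordism, which is a product outside the balls where $v$ and $v'$ differ. For generators $\mathfrak a,\mathfrak b$ at its ends, let $M(\mathfrak a,\mathfrak b)$ be the moduli space over the family of metrics that records the times of the saddles.

These spaces are regular, and translation acts freely except on constant trajectories. They have the usual compactness and gluing properties for broken trajectories, and each bubble costs at least four dimensions. Counting translation orbits in the one-dimensional spaces makes $\bigoplus_vC^\natural(K_v)$ a cube. We absorb the signs of [KM11a] into the orientations.

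**(K2)** One coordinate $c$ may range over all three labels. The families of metrics then have an extra end, where a neighborhood of a Möbius band in $\mathbb R\times B_c$ is pulled off. Solutions on this neighborhood are irreducible, while the limit on the neck has stabilizer $S^1$. So a sequence in a $d$-dimensional moduli space that goes to this end converges, outside the neighborhood, to a possibly broken solution of total dimension at most $d-2$. The count again gives a complex, and it is acyclic along each line in direction $c$.

**(K3)** The cube on $\{0,1\}^N$ gives the Kronheimer–Mrowka spectral sequence. Orienting the resolutions as boundaries of the black regions identifies its $E_1$-page with $\widetilde{CKh}(\mathcal D)$. The $\mathbb Z/4$-grading is $j-i$, up to a constant.

From now on, $X$ is the cube on $\{*,0\}^N$, where $S$ is the set of resolved crossings. Thus $X_\varnothing=C^\natural(K^*)$.

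### 4.2. Cutting down moduli spaces

Let $\mathcal B_c$ be the configuration space of $\Omega_c$, for $0\le c\le n$. All cobordisms in $X^c$ are products over $\Omega_c$. So a solution $A$ has a restriction $A_t\in\mathcal B_c$ at each time $t$.

We represent cochains on $\mathcal B_c$ by linear combinations of co-oriented loci $Z\subset\mathcal B_c\times Q$. Here $Q$ is a compact oriented manifold with corners, and $Z$ is a zero set or a degeneracy locus of generic sections. The degree is $|Z|=\operatorname{codim}Z-\dim Q$. The coboundary $\delta Z$ is the restriction to $\partial Q$, and $Z\cap Z'$ is the fiber product over $\mathcal B_c$.

For cochains of positive degree, define monotone maps of $X^c$ as follows.

- $m(Z)$ counts solutions with $A_0$ in $Z$, in moduli spaces of dimension $|Z|$.
- $m(Z,Z')$ counts pairs $(A,t)$ with $t>0$, $A_0$ in $Z'$ and $A_t$ in $Z$, in moduli spaces of dimension $|Z|+|Z'|-1$.

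The parameters in $Q$ are part of the data being counted. The cochains $Z$ and $Z'$ will always be defined by independent sections. As for an ordinary Floer complex, we absorb into $m$ signs that depend only on degrees.

**Lemma 4.1.** *For $|Z|\le2$ and for $|Z|+|Z'|\le3$, respectively,*
$$[D,m(Z)]=m(\delta Z),\tag{4.1}$$
$$[D,m(Z,Z')]=m(Z)m(Z')-m(Z\cap Z')-m(\delta Z,Z')-(-1)^{|Z|}m(Z,\delta Z').\tag{4.2}$$
*For $|Z|=3$ and for $|Z|+|Z'|=4$, the matrix entries between distinct generators are defined and satisfy the same equations.*

*Proof.* Impose the same conditions on moduli spaces of one more dimension, and count the ends of the resulting 1-manifolds.

A limit is a broken trajectory in which each marked time lies on some piece. An unmarked piece has dimension at least $1$. By transversality, a piece carrying the condition $Z$ has dimension at least $|Z|$. A piece carrying both conditions has dimension at least $|Z|+|Z'|-1$.

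So either one unmarked piece of dimension $1$ breaks off, or the two marks separate. These ends give the commutator and $m(Z)m(Z')$. The boundary $t=0$ gives $m(Z\cap Z')$, and the boundaries of the parameter spaces give the terms with $\delta$.

A bubble can occur only in a four-dimensional moduli space. The remaining trajectory then has dimension $0$, so it is constant and $\mathfrak a=\mathfrak b$. ∎

For $p\in K^*\cap\Omega_0$, let $V_p$ be the zero set of a section of $\mathbb K_p\to\mathcal B_0$, co-oriented by the orientation of the knot.

**Proposition 4.2.** *From $E_1$ onwards, the spectral sequence of $RX$ is the Kronheimer–Mrowka spectral sequence, and $\pi$ identifies its limit with $I^\natural(K^*)$. On $E_1$, the map $m(V_p)$ is $\lambda\varepsilon_pX_p$, where $\lambda=\pm2$ does not depend on $p$.*

*Proof.* We change one coordinate $c$ at a time. Write the complex of (K2) as $\mathbf C_*\oplus\mathbf C_0\oplus\mathbf C_1$. Let $G\colon\mathbf C_*\oplus\mathbf C_0\to\mathbf C_1$ be the corresponding part of its differential. The rotation of $\mathbf C_*\oplus\mathbf C_0$ in direction $c$ maps to $\mathbf C_0\oplus\mathbf C_1$ by
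$$\theta_cy+z\longmapsto -y+Gz\qquad(y\in\mathbf C_0,\ z\in\mathbf C_*\oplus\mathbf C_0).$$
This odd map super-commutes with the differentials. It is monotone in the other coordinates, so it extends to the rotations in the coordinates that have not yet been changed. By the acyclicity in (K2), it is a quasi-isomorphism at each vertex. After $n$ steps we reach the cube of (K3).

On the section $z\mapsto z-\theta_cD_{*0}z$ of $\pi_c$, this map is the component $\mathbf C_*\to\mathbf C_0\oplus\mathbf C_1$ of the differential. That is the map used in [KM11a] to identify the limit.

The map $m(V_p)$ is also defined on the complex of (K2). The proof of (4.1) uses moduli spaces of dimension at most $3$. At the extra end the outer limit has dimension at most $1$, so it misses $V_p$. Thus $m(V_p)$ is a chain map there, and it commutes with the above isomorphisms of $E_1$-pages.

On the homology of an oriented unlink, the Euler class of $\mathbb K_p$ acts as the handle operator of [KM11a, §8.3], which is $2X_p$, up to a universal sign [Xie18b, §§3–4, after Kr97]. On the circle carrying the base point it acts as zero, since the class is then 2-torsion. Finally, the orientation of the knot at $p$ differs from that of the resolution by $\varepsilon_p$. ∎

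### 4.3. A local representative of $\mu(\Sigma)$

Let $\Sigma$ be a Seifert surface of $K^*$, transverse to the spheres $\partial B_c$ and meeting $L$ in one point $z$. Put $\Sigma_0=\Sigma\cap\Omega_0$, and $\Sigma_c=\Sigma\cap B_c$ for $c\ge1$.

On $\mathcal B\times(\Sigma\setminus z)$, the bundle $\mathbb E$ is an ordinary bundle. Extend it over $z$ in one of the two standard ways. This changes $\mu(\Sigma)$ by a multiple of the Euler class of $\mathbb K_z$, which is rationally zero.

Parametrize the knot by $\tau\in[0,1]$, starting at the base point. The spheres $\partial B_c$ cut it into arcs $[\tau_{j-1},\tau_j]$ for $1\le j\le\ell$. Define $c(j)$ so that the $j$-th arc lies in $\Sigma_{c(j)}$.

Choose sections $\sigma,\sigma'$ of $\mathbb K$ over $\mathcal B\times K^*$. Choose sections $s_1,s_2$ of $\mathbb E\otimes\mathbb C$ over $\mathcal B\times\Sigma$ such that, on the boundary, $s_1$ trivializes $\mathbb O\otimes\mathbb C$ and $s_2=\sigma+\sqrt{-1}\,\sigma'$. We require that over $\Sigma_c$ all sections are pulled back from $\mathcal B_c$. To arrange this, first choose them generically over $\mathcal B_0\times\Sigma_0$, and then extend them over each $\mathcal B_c\times\Sigma_c$.

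The locus where $s_1$ and $s_2$ are dependent represents $p_1$, up to a universal sign. On the boundary it is $\{\sigma=\sigma'=0\}$. We name the following cochains.

- $V_j$ and $W_j$ are the zero sets of $\sigma$ over $\tau_j$ and over the $j$-th arc. We define $V'_j$ and $W'_j$ from $\sigma'$ in the same way.
- $\Pi_c$ is the dependency locus over $\Sigma_c$.
- $\Theta_c$ is the dependency locus over the part of $\partial\Sigma_c$ that lies on the spheres.
- $\nabla_j$ is the locus $\{\sigma_\tau=\sigma'_{\tau'}=0\}$ over the triangle $\tau_{j-1}\le\tau\le\tau'\le\tau_j$.

The cochains $V_j$, $V'_j$ and $\Theta_c$ all live on $\mathcal B_0$. We have
$$\delta W_j=V_{j-1}-V_j,\qquad \sum_c\Theta_c=0,\qquad V_\ell=-V_0.$$
The last equation holds because $\mathbb O$ is the Möbius bundle. The same equations hold with primes.

Orient the $\Pi_c$ so that their boundaries along the knot cancel the diagonal sides of the triangles. Then $P_c=\Pi_c+\sum_{j\in c}\nabla_j$ lives on $\mathcal B_c$, and
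$$\delta P_c=\Theta_c+\sum_{j\in c}(V_{j-1}\cap W'_j+W_j\cap V'_j),\qquad \delta\Theta_c=\sum_{j\in c}(V_j\cap V'_j-V_{j-1}\cap V'_{j-1}).\tag{4.3}$$

**Lemma 4.3.** *The cochain*
$$\mathbf u=\sum_cP_c+\sum_{j<k}W_j\cap W'_k-\frac12\sum_{j,k}W_j\cap W'_k$$
*is a cocycle on $\mathcal B$ representing $\pm4\mu(\Sigma)$, with a universal sign.*

*Proof.* Let $V_J$ be the zero set of $\sigma$ over an interval $J$, and put
$$\zeta_\tau=\tfrac12\big(V_{[\tau,1]}-V_{[0,\tau]}\big).$$
Since $V_\ell=-V_0$, the coboundary of $\zeta_\tau$ is the zero set of $\sigma_\tau$. Also $\zeta_1=-\zeta_0$. So $\zeta$ is a twisted primitive of the Euler cocycle, as in §3.2.

Write $\{\tau<\tau'\}$ for the locus $\{\sigma_\tau=\sigma'_{\tau'}=0\}$ over that half of the unit square. Then
$$\mathbf u=\sum_c\Pi_c-\tfrac12\big(\{\tau>\tau'\}-\{\tau<\tau'\}\big).$$
The first term is the Pontryagin cocycle integrated over $\Sigma$. The term subtracted is $\zeta\smile x$ integrated over the knot. Together they give $\pm\tilde p_1/[\Sigma]$. ∎

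We fix the sign convention for the slant product so that the sign in Lemma 4.3 is $+$.

### 4.4. Proof of Theorem 2

**Step 1. A sliding system.** Put $x_j=m(V_j)$ and $\xi_j=m(W_j)$, and likewise with primes. Put
$$u_c=m(P_c)+\sum_{j\in c}\big(m(V_{j-1},W'_j)+m(W_j,V'_j)\big)\quad\text{on }X^c,$$
$$\vartheta_c=m(\Theta_c)+\sum_{j\in c}\big(m(V_j,V'_j)-m(V_{j-1},V'_{j-1})\big)\quad\text{on }X.$$
By Lemma 4.1 and (4.3), these maps satisfy all the conditions of Definition 2.3, except that (2.1) may fail on the diagonal.

**Step 2. Removing the diagonal error.** Let $J_c$ be the left-hand side of (2.1) minus the right-hand side. It is a chain map that is diagonal in the basis of generators, and $\sum_cJ_c=0$. Applying $[D,\cdot]$ to (2.2) shows that $J_c$ vanishes on $X^c$.

By Proposition 4.2, the maps $x_jx'_j$ act as zero on $E_1$, since $X_p^2=0$. Hence $J_c$ acts as zero on every $H(X_{\ge T})$.

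The joint eigenspaces of the $J_c$ split $X$ as a sum of cubes. Let $X^+$ be the sum of those on which some $J_c$ is nonzero. Then every $X^+_{\ge T}$ is acyclic. By downward induction on $S$, every $X^+_S$ is acyclic. So the complex of monotone endomorphisms of $X^+$ is acyclic, and there is a monotone $h$ with $[D,h]=1$ on $X^+$.

Extend $h$ by zero, and replace $\vartheta_c$ by $\vartheta_c-hJ_c$. Now (2.1) holds. The sum of the $\vartheta_c$ is still zero, and (2.2) is unchanged because $J_c$ vanishes on $X^c$. We have a sliding system.

**Step 3. The map on the limit.** On $X_\varnothing$, equation (4.2) and the telescoping in (2.4) give
$$u-m(\mathbf u)=\Big[D,\ \sum_{j<k}m(W_j,W'_k)-\frac12\sum_{j,k}m(W_j,W'_k)\Big].$$
By Lemma 4.3, $u$ induces $4\mu$ on $I^\natural(K^*)$. So does the map $U$ of Proposition 2.4.

**Step 4. The map on $E_1$.** Suppose that the $j$-th arc passes from $p$ to $q$ through the crossing $c$. Propositions 2.4 and 4.2 give
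$$[d_c,\eta_j]=\lambda(\varepsilon_pX_p-\varepsilon_qX_q).$$
By (1.1), the difference $\rho=\eta_j-\lambda\varepsilon_p\chi_c$ satisfies $d_c\rho=0$ and $\rho d_c=0$ on each edge in direction $c$. In the reduced Khovanov complex, a merge is surjective and a split is injective. Hence $\rho=0$. The same argument applies to $\eta'_j$.

So the maps $\eta_j=\eta'_j$ with $c(j)\neq0$ are $\lambda\hat\chi_1,\dots,\lambda\hat\chi_{2n}$, in this order. Their sum is zero, and therefore $U$ induces $\lambda^2\mathsf e=4\mathsf e$ on $E_1$.

The chain map $\frac14U$ lowers the filtration by at most $2$. So it induces a map of spectral sequences, which is $\mathsf e$ on $E_1$ and the leading term of $\mu$ on $E_\infty$. ∎

### 4.5. The flip symmetry on the cube

Let $H_{\rm ev}$ and $H_{\rm odd}$ be the sums of the $2\kappa a$-eigenspaces of $\mu$ in $I^\natural(K^*)$, for even and odd $a$ respectively.

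**Proposition 4.4.** *The spectral sequence is the direct sum of its parts with $j\equiv0$ and $j\equiv2$ mod $4$. In particular, $d_r=0$ unless $r\equiv1$ mod $4$. The two parts converge to $H_{\rm ev}$ and $H_{\rm odd}$ in some order, and each of these satisfies the hypotheses of Lemma 2.5.*

*Proof.* By Alexander duality, the line bundle of §3.3 extends over the complement of each saddle cobordism, with holonomy $-1$ around it. So the flip identifies $X$ with the cube defined by the transported perturbations and orientations. Compose it with the continuation map between the two cubes (cf. [KM14]). We obtain a homogeneous monotone chain map $\iota$ of $X$. It is a quasi-isomorphism on each $X_S$, and it induces the flip on $I^\natural(K^*)$.

Continuation commutes with $m(V_p)$ up to a monotone homotopy, by the proof of (4.1). The flip reverses the orientation of $\mathbb K_p$. Hence $\iota$ anticommutes with every $X_p$ on $E_1$.

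So $(-1)^{j/2}\iota$ is an automorphism of $E_1$ that preserves each vertex and commutes with the differential and the dots. A vertex is free of rank one over the algebra $\mathbb C[X_1,\dots,X_s]/(X_1^2,\dots,X_s^2)$ of its unmarked circles. The automorphism is therefore multiplication by a unit at each vertex. In particular, it has degree $0$. The edge maps are nonzero, so all these units have the same constant term.

Thus the generalized eigenspaces of $\iota$ on $E_1$ are the parts with $j\equiv0$ and $j\equiv2$ mod $4$. The generalized eigenspaces of $\iota$ split $RX$ as a graded filtered complex, so they split the spectral sequence. Proposition 3.3 identifies the limits.

On each part, the $\mathbb Z/4$-grading $j-i$ is a constant minus $i$. This is the hypothesis of Lemma 2.5. Since $d_r$ has degree $-1$ and raises $i$ by $r$, it vanishes unless $r\equiv1$ mod $4$. ∎

## 5. Applications and computations

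### 5.1. Proofs of Theorems 3 and 4

*Proof of Theorem 3.* Apply Lemma 2.5 to $H_{\rm ev}$ and $H_{\rm odd}$, and add the results. By Theorems 1 and 2,
$$2\sum_{a>0}k_a\le2\operatorname{rank}\mathsf e_\infty,\qquad k_b+k_{b'}\le\dim\ker\mathsf e_\infty.\tag{5.1}$$
The $\mathbb C[\mathsf e]$-module $E_\infty$ is a subquotient of $\widetilde{Kh}(K)$. The rank of $\mathsf e$ cannot increase on passing to a submodule or a quotient. Neither can $\dim\ker\mathsf e=\dim\operatorname{coker}\mathsf e$. So (5.1) also holds with $\mathsf e$ in place of $\mathsf e_\infty$. ∎

**Proposition 5.1.** *We have $\mathsf e_\infty^{\,g+1}=0$. In particular, if the spectral sequence collapses at $E_2$, then $\mathsf e^{g+1}=0$ on $\widetilde{Kh}(K)$.*

*Proof.* On each of $H_{\rm ev}$ and $H_{\rm odd}$, the operator $\mu$ is diagonalizable with at most $g+1$ distinct eigenvalues. So $\mu^{g+1}$ is a linear combination of lower powers, and it lowers the filtration by at most $2g$. ∎

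**Corollary 5.2.** *If $K$ is an alternating knot of genus one, then $\mathsf e^2=0$ and $\operatorname{rank}\mathsf e=|\Delta_1|$.*

*Proof.* For an alternating knot,
$$\dim\widetilde{Kh}(K)=\det K\le\sum_a|\Delta_a|\le\sum_ak_a\le\dim\widetilde{Kh}(K).$$
So the spectral sequence collapses and $k_a=|\Delta_a|$. In genus one, both bounds of Theorem 3 equal $k_1$, taking $(b,b')=(0,1)$. ∎

For twist knots, this agrees with the direct computation in [San26a, §5].

*Proof of Theorem 4.* If $K$ is nontrivial, then $g\ge1$ and $k_g\ge1$ [KM10a, Proposition 7.16]. So $\mathsf e\ne0$ by Theorem 3. For the unknot, $\mathsf e=0$ for degree reasons.

Suppose that $\operatorname{rank}\mathsf e=1$. Then $k_g=1$, and $k_a=0$ for $0<a<g$. The first condition implies that $K$ is fibered [KM10a, KM10b]. A nontrivial fibered knot has $k_{g-1}\ne0$ [BS22], so $g=1$. The fibered knots of genus one are the trefoils and the figure-eight knot. Conversely, these have $\operatorname{rank}\mathsf e=1$ by Corollary 5.2. ∎

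### 5.2. The $(4,5)$-torus knot

In this subsection we use the usual sign for the quantum grading, so that $\mathsf e$ has bidegree $(-2,-4)$. The reduced Khovanov homology of the positive torus knot $T_{4,5}$ has one generator in each of the bidegrees
$$(0,12),\ (2,16),\ (3,18),\ (4,18),\ (5,22),\ (6,20),\ (7,24),\ (8,24),\ (9,26).$$
The limit of the spectral sequence has dimension $7$ [KM14, §11].

**Proposition 5.3.** *The only nonzero higher differential for $T_{4,5}$ is $d_5\colon(4,18)\to(9,26)$. The operator $\mathsf e$ has rank $3$.*

*Proof.* The Alexander polynomial is $t^6-t^5+t^2-1+t^{-2}-t^{-5}+t^{-6}$. So $\operatorname{rank}\mathsf e_\infty\ge3$ by (5.1). For degree reasons, $\mathsf e$ can have only the three components
$$(2,16)\to(0,12),\qquad(5,22)\to(3,18),\qquad(8,24)\to(6,20).$$
Hence all three are nonzero, and these six generators survive. The differential therefore connects two of the generators in homological degrees $4$, $7$ and $9$. Its length is $1$ mod $4$ by Proposition 4.4, so it goes from degree $4$ to degree $9$. ∎

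This differential has the same bidegree as the one in Dowlin's spectral sequence to knot Floer homology [Dow24, Example 7.5].

### 5.3. The Conway and Kinoshita–Terasaka knots

Both knots have $\dim\widetilde{Kh}=33$. Their knot Floer homology has the dimensions listed below for $a=0,1,2,3$ [BG12]. Kronheimer and Mrowka's conjectured isomorphism [KM10a] predicts that these are the numbers $k_a$. We use the prediction only as a check on Theorem 3. The last column is read from [San26a, §6].

| knot | predicted $k_0,k_1,k_2,k_3$ | resulting bounds | $\operatorname{rank}\mathsf e$ |
|---|---|---|---|
| Kinoshita–Terasaka | $13,8,2,0$ | $10\le\operatorname{rank}\mathsf e\le12$ | $12$ |
| Conway | $5,6,6,2$ | $14\le\operatorname{rank}\mathsf e\le21$ | $16$ |

The two intervals are disjoint. With these values of $k_a$, the Alexander gradings alone force $\mathsf e$ to distinguish the two knots.
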